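# Linear forms in crystalline periods and Siegel's theorem for singular moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha$ be any algebraic number and $S$ any finite set of primes. We prove that $j-\alpha$ is an $S$-unit for only finitely many singular moduli $j$, with an effective bound. For this we prove the conjecture of Herrero, Menares and Rivera-Letelier that every algebraic number is $p$-adically badly approximable by singular moduli. Both results come from a crystalline analogue of Wüstholz's theorem on periods of abelian varieties, together with a Baker-type lower bound. The same theorem gives the transcendence of $\Gamma_p(1/4)$ for $p\equiv3\pmod 4$, and of Katz's $p$-adic $E_2$ at ordinary non-CM elliptic curves over $\overline{\mathbb Q}$.

## 1. Introduction

### 1.1. Previous results

A *singular modulus* is the $j$-invariant of an elliptic curve with complex multiplication (CM). We write $\Delta$ for the discriminant of its endomorphism ring. Bilu, Habegger and Kühne [BHK] proved that no singular modulus is a unit. They proposed extending this to differences $j-\alpha$, to $S$-units, and to an effective analogue of Siegel's theorem on integral points. The best previous results are as follows.

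* **$S$ empty.** For each algebraic $\alpha$, only finitely many $j-\alpha$ are units (Habegger [Ha]; see also Schmid [Sc]). There are none if $\alpha$ is a singular modulus (Li [Li]).
* **$\alpha$ a singular modulus.** For each finite $S$, only finitely many $j-\alpha$ are $S$-units (Herrero, Menares and Rivera-Letelier [HMR]). That proof is ineffective. Campagna [Ca] gave effective bounds for certain sets $S$.

The general case has remained open; see [Wa, Remark 1]. The obstacle is that one conjugate of $j$ might be extremely close to $\alpha$ at a supersingular prime $p$. Liouville's inequality gives only $-\log|j-\alpha|_p\le|\Delta|^{1/2+o(1)}$, which is too weak. A logarithmic bound is conjectured in [HMR, §1.3], and proved there when $\alpha$ is a singular modulus.

### 1.2. New results on singular moduli

**Theorem A.** *Let $\alpha\in\overline{\mathbb Q}$ and let $S$ be a finite set of primes. There is an effectively computable $\Delta_0(\alpha,S)$ such that, for every singular modulus $j$ with $|\Delta|>\Delta_0$, the number $j-\alpha$ has positive valuation at some prime ideal not above $S$. In particular, $j-\alpha$ is an $S$-unit for only finitely many $j$.*

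**Corollary (Siegel's theorem for special points).** *Let $Y$ be a smooth projective curve over $\overline{\mathbb Q}$ with a non-constant map $J:Y\to\mathbb P^1$, for example a modular curve with its $j$-map. Let $\varphi\in\overline{\mathbb Q}(Y)$ have a pole at a point where $J$ is finite. Then there are only finitely many points $P$ such that $J(P)$ is a singular modulus and $\varphi(P)$ is an $S$-integer.*

From now on, fix a prime $p$ and an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$, with $|p|_p=1/p$.

**Theorem B.** *For every $\alpha\in\overline{\mathbb Q}$ there is an effectively computable $c(\alpha,p)$ such that every singular modulus $j\ne\alpha$ satisfies*
$$|j-\alpha|_p\ge|\Delta|^{-c(\alpha,p)}.$$

This proves the conjecture of [HMR]. Their formulation has the class number in place of $|\Delta|$, which is equivalent by Siegel's class number estimate. Our effectivity statements do not use the recent exclusion of Landau–Siegel zeros [OA].

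### 1.3. New results on $p$-adic periods

For a smooth projective variety $Z$ over $\overline{\mathbb F}_p$, let $H_{\rm cr}(Z)$ be its first crystalline cohomology with coefficients in $\overline{\mathbb Q}_p$. It carries the norm $\|\cdot\|$ given by integral crystalline cohomology.

Let $A$ be an abelian variety of dimension $g$ over $\overline{\mathbb Q}$ with good reduction $A_0$. A subscript $0$ will also denote the reduction of a homomorphism. The first de Rham cohomology $H_{\rm dR}(A)$ is a $\overline{\mathbb Q}$-structure on $H_{\rm cr}(A_0)$ [BO]. Fix a basis $\omega_1,\dots,\omega_{2g}$ of $H_{\rm dR}(A)$ whose first $g$ members are invariant differential forms.

For $H\ge3$, say that $\omega=\sum\beta_l\omega_l$ has *type $(d,H)$* if the $\beta_l$ are algebraic integers in a number field of degree at most $d$ and all their complex conjugates have modulus at most $H$.

**Theorem C.** *Let $\gamma:Z\to A_0$ be a homomorphism of abelian varieties over $\overline{\mathbb F}_p$.*

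1. *If $\omega\in H_{\rm dR}(A)$ and $\gamma^*\omega=0$, then there is a surjective homomorphism $q:A\to Q$ of abelian varieties over $\overline{\mathbb Q}$ with $q_0\circ\gamma=0$ and $\omega\in q^*H_{\rm dR}(Q)$.*
2. *For each $d$ there is an effectively computable $c$ such that every invariant form $\omega$ of type $(d,H)$ satisfies either $\gamma^*\omega=0$ or $\|\gamma^*\omega\|\ge H^{-c}$.*

Part 1 is the analogue of Wüstholz's theorem on vanishing periods [Wü], with $\gamma$ in place of a topological cycle. The known $p$-adic analytic subgroup theorem [FP] concerns logarithms of algebraic points and does not cover these periods.

**Theorem D.** *Let $A,B$ be abelian varieties and $E$ a non-CM elliptic curve, all over $\overline{\mathbb Q}$ with good reduction.*

* **(a)** *Let $\psi:A_0\to B_0$ be a homomorphism. If $\psi^*H_{\rm dR}(B)\subset H_{\rm dR}(A)$, then a non-zero multiple of $\psi$ lifts to a homomorphism $A\to B$. If $B$ is simple, it suffices that $\psi^*\omega\in H_{\rm dR}(A)$ for one non-zero $\omega\in H_{\rm dR}(B)$.*
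* **(b)** *If $E_0$ is ordinary, neither Frobenius eigenline is defined over $\overline{\mathbb Q}$. Hence Katz's $p$-adic $E_2(E,\omega)$ is transcendental for every non-zero invariant form $\omega$ over $\overline{\mathbb Q}$.*
* **(c)** *If $E_0$ is supersingular, the Hodge line is a transcendental point of $\mathbb P(H_{\rm cr}(E_0))$, for the $\overline{\mathbb Q}$-structure defined by $\operatorname{End}(E_0)\otimes\overline{\mathbb Q}\cong M_2(\overline{\mathbb Q})$.*
* **(d)** *Let $p$ be odd and let $\Gamma_p$ be Morita's gamma function. Then $\Gamma_p(1/4)$ is transcendental if $p\equiv3\pmod4$, and $\Gamma_p(1/3)$ is transcendental if $p\equiv2\pmod 3$.*

These statements concern André's $p$-adic periods [An, AF]. Part (a) answers the question on abelian varieties in [AF, §3]. Part (b) answers [SB, Question 8.13], which asks whether $E_2(E,\omega)$ can vanish. Part (c) is a $p$-adic form of Schneider's theorem on $\tau$ and $j(\tau)$. Part (d) proves cases of the transcendence expected in [AF, §5].

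### 1.4. The method

The $p$-adic exponential has no periods. Our substitute for a period is a complete curve $C$ in the special fibre. If the class of $\omega$ vanishes on $C$, then a primitive of $\omega$ extends to the whole $p$-adic tube around $C$.

Near a point, making a function small to order $k$ costs about $k^{g+1}$ congruence conditions. Along the complete curve $C$, it costs only about $Dk^g$ conditions for a section of degree $D$. This saving, for $k$ much larger than $D$, replaces the Schwarz lemma.

Several ingredients are borrowed:

* Counting sections on neighbourhoods of a complete curve goes back to the algebraization theorems of Hartshorne, Bogomolov–McQuillan and Bost [Bo].
* Choosing an auxiliary function to be small, rather than to vanish, follows Waldschmidt.
* The extra additive variable and the treatment of denominators are devices of Hirata-Kohno and Chudnovsky; see [DH].
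* Turning $p$-adic proximity into endomorphisms follows Gross–Zagier [GZ] and Charles [Ch].
* Section 6 follows the height comparison of [Ha, BHK].

## 2. Quoted results

**(F1) Functoriality [BO].** Pull-back on $H_{\rm cr}$ is additive in homomorphisms of abelian varieties. For a homomorphism $a$ in characteristic zero, $a_0^*=a^*$. An endomorphism of an elliptic curve has its usual characteristic polynomial on $H_{\rm cr}$.

**(F2) Tubes [Be, §1].** Let $\mathcal A$ be an abelian scheme over the integers of a finite extension $F/\mathbb Q_p$, and let $C$ be a smooth closed subvariety of its special fibre $A_0$. Let $]C[$ be the rigid space of points reducing into $C$. Then $H_{\rm cr}(C)=H^1_{\rm dR}(]C[)\otimes_F\overline{\mathbb Q}_p$, and the map $H_{\rm cr}(A_0)\to H_{\rm cr}(C)$ is restriction of de Rham classes.

**(F3) Serre–Tate and Grothendieck–Messing theory [Me, Ch. V; BO].** Let $\mathcal E,\mathcal E'$ be elliptic curves over the integers of a finite extension of $\mathbb Q_p$, identified modulo $p^n$ with $n\ge2$. Their integral de Rham lattices coincide in $H_{\rm cr}(E_0)$, compatibly with the given identification modulo $p^n$. If their Hodge lines also coincide, then $\mathcal E\cong\mathcal E'$.

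**(F4) Philippon's zero estimate [Ph, Théorème 2.1].** Let $G$ be a product of connected commutative algebraic groups over $\mathbb C$, each with a fixed projective embedding. There is an effective $c_G$ with the following property. Suppose a multihomogeneous polynomial of positive multidegree $\mathbf D$ is not identically zero on $G$, and vanishes at the origin to order greater than $T$ along a subspace $W\subset\operatorname{Lie}G$. Then some connected algebraic subgroup $G'\ne G$ satisfies
$$T^{s}\deg_{\mathbf D}G'\le c_G\deg_{\mathbf D}G,\qquad s=\dim W-\dim(W\cap\operatorname{Lie}G').$$
Here $\deg_{\mathbf D}$ is the degree of the Zariski closure with respect to $\mathcal O(\mathbf D)$.

**(F5) Masser's measure [Ma, Theorem I].** If $j(\tau_0)$ is algebraic, there is an effective $c$ such that $\log|\tau-\tau_0|\ge-c(\log H)^4$ for all $H\ge3$ and all quadratic $\tau\ne\tau_0$ of naive height at most $H$. For quadratic $\tau_0$ this follows from Liouville's inequality.

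**(F6) Heights [BHK, Propositions 4.1 and 4.3].** Let $h$ be the absolute logarithmic height and $\operatorname{cl}(\Delta)=[\mathbb Q(j):\mathbb Q]$ the class number. For $|\Delta|\ge16$,
$$h(j)\ge\log|\Delta|-10,\qquad h(j)\ge3|\Delta|^{1/2}/\operatorname{cl}(\Delta).$$

## 3. The auxiliary polynomial

### 3.1. Statement

Keep the notation of Theorem C and assume $\gamma\ne0$. Choose a very ample line bundle $L$ on $A$ and a section $\theta$ with $\theta(0)\ne0$. Choose local parameters $t=(t_1,\dots,t_g)$ at $0$ with $\theta t_i\in H^0(A,L)$.

Every class in $H_{\rm dR}(A)$ is represented by a closed rational $1$-form $\eta$ such that, on each affine open $U$,
$$\eta=\sigma_U+dr_U,\qquad\sigma_U\text{ regular on }U,\quad\theta r_U\in\Gamma(U,L).\tag{1}$$
The class is that of the Čech–de Rham cocycle $(\sigma_U,\ r_V-r_U)$. To obtain $\eta$, take any representing cocycle and split its $\mathcal O_A$-component using $H^1(A,L)=0$. The local choices of $r_U$ differ by regular functions, so (1) holds on every affine open.

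Choose such forms $\eta_l$ for the $\omega_l$, with $\eta_l=\omega_l$ for $l\le g$. All these data are defined over a number field $K$. Let $f_l\in K[[t]]$ be the primitive of $\eta_l$ with $f_l(0)=0$. For $\omega=\sum\beta_l\omega_l$ put $f=\sum\beta_lf_l$.

**Proposition 1.** *Given positive integers $d,\kappa$, there is an effective integer $u_0\ge3$ with the following property. Let $u\ge u_0$ be an integer, let $\omega$ have type $(d,H)$, and put*
$$m=u^g,\qquad D=\lceil m\log H\rceil,\qquad T=\kappa uD,\qquad k=\lceil u(\log u)^2\rceil D.$$
*If $\|\gamma^*\omega\|\le e^{-k}$, then there is a non-zero $P\in\mathbb Z[t,X]$, of total degree at most $D$ in $t$ and degree at most $m$ in $X$, such that $P(t,f)$ has no terms of degree at most $T$.*

In this section $c$ denotes effective constants, which may change from line to line. They depend on the fixed data and on $d$, but not on $\kappa,u,H$ or $\omega$. Unmarked absolute values are $p$-adic.

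### 3.2. A neighbourhood of a complete curve

By Poincaré's reducibility theorem there are a homomorphism $\delta:A_0\to Z$ and an integer $n_0\ge1$ with $\gamma\delta\gamma=n_0\gamma$. By Bertini's theorem and translation, $\gamma(Z)$ contains a smooth connected projective curve $C$ through $0$. The map $\gamma\delta$ is multiplication by $n_0$ on $\gamma(Z)$. Hence every class killed by $\gamma^*$ restricts to zero on $C$.

Choose a finite extension $F_0/\mathbb Q_p$ containing $K$ and all the finitely many extensions of $\mathbb Q_p$ of degree at most $d$. Enlarge it so that $(A,L)$ extends to an abelian scheme with a line bundle $(\mathcal A,\mathcal L)$, and so that $Z,\gamma,\delta,C$ are defined over its residue field. Put $F=F_0(\pi)$, where $\pi^2$ is a uniformizer of $F_0$. Let $\mathcal O$ be the ring of integers of $F$.

Cover $C$ by finitely many affine opens $\mathcal U\subset\mathcal A$ with étale coordinates $(x,y_2,\dots,y_g)$, all defined over the integers of $F_0$, such that $C\cap\mathcal U$ has ideal $(\pi^2,y_2,\dots,y_g)$.

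Now extend scalars to $\mathcal O$ and adjoin $Y_i=y_i/\pi$ to the coordinate ring of $\mathcal U$. The resulting scheme is the pull-back of the étale map $\mathcal U\to\mathbb A^g$ along $(x,Y)\mapsto(x,\pi Y)$. It is therefore smooth over $\mathcal O$. On overlaps we have $y'=\Phi y+\pi^2z$ for an integral matrix $\Phi$ and an integral vector $z$, so
$$Y'=\Phi Y+\pi z.\tag{2}$$
These schemes therefore glue. Let $\mathcal X$ be the $\pi$-adic completion of the result. Its generic fibre is the part $\max|y_i|\le|\pi|$ of the tube $]C[$.

By (2), the ideals $(\pi,Y_2,\dots,Y_g)$ glue to an ideal sheaf $\mathcal J$ with $\mathcal O_{\mathcal X}/\mathcal J=\mathcal O_C$. Thus the special fibre of $\mathcal X$ maps to $C$, and $\mathcal J$ defines a section of this map.

**Lemma 2.** *For $n,k\ge1$, the group $H^0(\mathcal X,\mathcal L^n/\mathcal J^k\mathcal L^n)$ has at most $\exp(cnk^g)$ elements.*

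*Proof.* Let $\mathcal N$ be the conormal bundle of $C$ in $A_0$. By (2) there is an exact sequence
$$0\to\mathcal O_C\to\mathcal J/\mathcal J^2\to\mathcal N\to0.$$
The bundle $\mathcal N$ embeds in the trivial bundle $\Omega^1_{A_0}|_C$. Intersecting it with a flag of trivial subbundles gives a filtration whose quotients are line bundles of degree at most $0$.

Since $\mathcal J$ is locally generated by a regular sequence, $\mathcal J^i/\mathcal J^{i+1}=\operatorname{Sym}^i(\mathcal J/\mathcal J^2)$. Hence $\mathcal O_{\mathcal X}/\mathcal J^k$ has a filtration with $\binom{k+g-1}{g}\le k^g$ quotients, each a line bundle on $C$ of degree at most $0$. After twisting by $\mathcal L^n$, each quotient has at most $n\deg(\mathcal L|_C)+1$ independent sections over the finite residue field. ∎

**Lemma 3.** *There is an effective integer $a\ge0$ with the following property. If $\beta'\in\mathcal O^{2g}$ and $\gamma^*\sum\beta'_l\omega_l=0$, then $p^a\theta\sum\beta'_lf_l$ is the germ at $0$ of an element of $H^0(\mathcal X,\mathcal L)$.*

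*Proof.* Fix a decomposition (1) of each $\eta_l$ on the generic fibre $U$ of each $\mathcal U$. Taking linear combinations gives $\sum\beta'_l\eta_l=\sigma_U+dr_U$. After multiplying $\beta'$ by a fixed power of $p$, we may assume that all $\sigma_U$, $\theta r_U$ and $r_V-r_U$ are integral. We may also assume that $r_U(0)$ is integral whenever $\mathcal U$ contains the origin of $A_0$.

By (F2), the cocycle $(\sigma_U,r_V-r_U)$ is a coboundary on $]C[$. So there are analytic functions $w_U$ on $]C\cap\mathcal U[$ with
$$dw_U=\sigma_U,\qquad w_U-w_V=r_V-r_U.$$
The functions $w_U+r_U$ glue to a primitive of $\sum\beta'_l\eta_l$. Add a constant so that it vanishes at $0$. Its germ is then $\sum\beta'_lf_l$, and its product with $\theta$ is an analytic section of $L$.

It remains to bound the $w_U$ on the generic fibre of $\mathcal X$. We claim they are bounded by
$$b=\max\Big(1,\ \max_{n\ge1}|\pi^n/n|\Big).$$
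Suppose their largest supremum norm exceeds $b$. As $\mathcal X$ is smooth, this norm equals $|\lambda|$ for some $\lambda\in F$. The reductions of the $w_U/\lambda$ then glue to a non-zero function $\bar w$ on the reduced special fibre of $\mathcal X$.

Termwise integration of $\sigma_U$ shows that $w_U$ varies by at most $b$ on any polydisc of radius $|\pi|$ in the coordinates $(x,y)$. So $\bar w$ is constant on the fibres over $C$. It is also constant on the section defined by $\mathcal J$, because $C$ is complete and connected. Finally it vanishes at the origin, since $w_U(0)=-r_U(0)$. Thus $\bar w=0$, a contradiction. ∎

### 3.3. Proof of Proposition 1

**Step 1: a nearby exact relation.** Put
$$\omega'=\omega-n_0^{-1}\delta^*\gamma^*\omega=\sum\beta'_l\omega_l,\qquad\beta'_l\in F.$$
Then $\gamma^*\omega'=0$ and
$$\max_l|\beta_l-\beta'_l|\le ce^{-k}.\tag{3}$$
The constant is effective: $\delta^*$ preserves crystalline lattices, and the crystalline and de Rham lattices differ by a power of $p$ bounded in terms of the ramification index [BO, §2].

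For large $u$ we have $\beta'\in\mathcal O^{2g}$. Put $f'=\sum\beta'_lf_l$. By Lemma 3, after increasing $a$, each of $p^a\theta$, $p^a\theta t_i$ and $p^a\theta f'$ lies in $H^0(\mathcal X,\mathcal L)$.

**Step 2: the box principle.** Every $P\in\mathbb Z[t,X]$ of the allowed degrees gives a section
$$(p^a\theta)^{D+m}P(t,f')\in H^0(\mathcal X,\mathcal L^{D+m}).\tag{4}$$
The number of allowed monomials is $M=(m+1)\binom{D+g}{g}\ge mD^g/g!$. Note that $m\le D$. By Lemma 2 and the box principle, there is a non-zero $P$ for which (4) is a section of $\mathcal J^k\mathcal L^{D+m}$ and
$$\log\|P\|_1\le\log M+\frac{cDk^g}{M}\le cD(\log u)^{2g}.\tag{5}$$
Here $\|P\|_1$ is the sum of the ordinary absolute values of the coefficients.

Let $\xi$ be a coefficient of $P(t,f)$ in degree at most $T$. We show that $\xi=0$.

**Step 3: an upper bound.** Fix $\rho\in(0,1]$ so small that $\max|t_i|\le\rho$ parametrizes a polydisc about $0\in A$ on which:

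* every point is congruent to $0$ modulo $\pi^2$;
* $\theta$ has constant norm;
* each $f_l$ converges and is bounded by $1$.

The zero section is defined over $F_0$, so $|y_i|\le|\pi|^2$ on this polydisc. Every local section of $\mathcal J$ is therefore bounded there by $|\pi|$. Step 2 gives $|P(t,f')|\le c^D|\pi|^k$ on the polydisc. By (3), also $|P(t,f)-P(t,f')|\le ce^{-k}$. Cauchy's inequality yields
$$\log|\xi|\le cT-k/c.\tag{6}$$

**Step 4: a lower bound.** Each $\partial f_l/\partial t_i$ is a rational function on $A$, regular at $0$, and so an algebraic power series in $t$. Apply Eisenstein's theorem and integrate. We obtain a fixed integer $b_0\ge1$ such that $nb_0^{\,n}$ clears the denominators of the degree $n$ part of every $f_l$.

Consider a product of at most $m$ such homogeneous parts, of degrees $n_1\ge n_2\ge\cdots$ with sum at most $T$. Then $n_i\le T/i$. Hence $\Lambda\xi$ is an algebraic integer, where
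$$\Lambda=b_0^{\,T}\prod_{i=1}^m\operatorname{lcm}(1,\dots,\lfloor T/i\rfloor).$$
Chebyshev's estimate gives $\log\Lambda\le cT\log u$.

Under every complex embedding, the $f_l$ converge and are bounded by $1$ on a fixed complex polydisc. So all conjugates of $\xi$ have modulus at most $\|P\|_1(2gH)^mc^T$. The degree of $\xi$ is at most $d[K:\mathbb Q]$, and $m\log H\le D$. If $\xi\ne0$, taking the norm of $\Lambda\xi$ and using (5) gives
$$\log|\xi|\ge-c\big(D(\log u)^{2g}+T\log u\big).\tag{7}$$

Combining (6) and (7) and dividing by $D$, we get
$$u(\log u)^2\le c\big((\log u)^{2g}+\kappa u\log u\big).$$
This is false for $u\ge u_0$, with $u_0$ independent of $H$ and $\omega$. Hence $\xi=0$. ∎

## 4. Proof of Theorem C

We use induction on $g$. Both parts are trivial if $\gamma=0$, so assume $\gamma\ne0$.

For an abelian subvariety $A'\subset A$, the quotient $A/A'$ has good reduction, and
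$$0\to H_{\rm dR}(A/A')\to H_{\rm dR}(A)\to H_{\rm dR}(A')\to0\tag{8}$$
is exact. To apply (F4) we embed $\overline{\mathbb Q}$ in $\mathbb C$. All abelian subvarieties of $A_{\mathbb C}$ are defined over $\overline{\mathbb Q}$.

### Part 1

It suffices to find $A'\ne0$ with $\omega|_{A'}=0$. Indeed, $\omega$ then comes from $A/A'$ by (8), and induction applies to $Z\to(A/A')_0$.

After scaling, $\omega$ has some type $(d,H)$, which we fix. Write $\eta=\sum\beta_l\eta_l$ as in (1). Glue the spaces $U\times\mathbb A^1$, with fibre coordinates $X_U$, by the rule $X_U-X_V=r_V-r_U$. This gives a $\mathbb G_a$-torsor $G\to A$ with a rational function $X=X_U+r_U$.

Since $\operatorname{Ext}(A,\mathbb G_a)=H^1(A,\mathcal O_A)$ [Se, Ch. VII], the torsor $G$ is a commutative algebraic group extending $A$ by $\mathbb G_a$. We take as origin the point above $0$ with $X=0$.

The form $\Omega=\eta-dX=\sigma_U-dX_U$ is regular and $\mathbb G_a$-invariant. Its pairing with an invariant vector field descends to $A$ and is therefore constant. So $\Omega$ is invariant. Let $W\subset\operatorname{Lie}G$ be its kernel, of dimension $g$. Near the origin, $\exp W$ is the graph $X=f$.

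Fix a projective embedding of $G$. The functions $t_1,\dots,t_g,X$ are algebraically independent and regular at the origin. Write them as quotients of forms with a common denominator that does not vanish there. The polynomial of Proposition 1 then gives a form of degree $O(D)$, non-zero on $G$, which vanishes to order greater than $T$ along $W$. By (F4), some connected $G'\ne G$ satisfies
$$(\kappa uD)^s\le c_1D^{\,g+1-\dim G'},$$
where $c_1\ge1$ is independent of $\kappa$ and $u$. Choose $\kappa>2c_1\log H$, and then $u=u_0$.

* If $\operatorname{Lie}G'\not\subset W$, then $s=g+1-\dim G'\ge1$. This gives $\kappa u\le c_1$, which is false.
* If $G'=0$, then $s=g$. This gives $(\kappa u)^g\le c_1D\le2c_1u^g\log H$, which is false.

Hence $G'\ne0$ and $\Omega|_{G'}=0$. In particular $G'\cap\mathbb G_a=0$, so $G'$ maps isomorphically onto an abelian subvariety $A'\ne0$. On $G'$ we have $dX_U=\sigma_U$ and $X_U-X_V=r_V-r_U$. Thus the cocycle of $\omega$ is a coboundary on $A'$. ∎

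### Part 2

Take $G=\mathbb G_a\times A\subset\mathbb P^1\times\mathbb P(H^0(A,L))$ and $W=\ker(\omega-dX)$. The group $G$ does not depend on $\omega$.

Suppose $\|\gamma^*\omega\|\le e^{-k}$, in the notation of Proposition 1. We obtain a form of bidegree $(m,D)$ vanishing to order greater than $T$ along $W$. Every connected subgroup of $G$ is $V\times A'$, with $V=0$ or $V=\mathbb G_a$. So (F4) gives a proper subgroup of this form with
$$(\kappa uD)^s\,m^{\dim V}D^{b}\deg_LA'\le c_2\,mD^g,\qquad b=\dim A'.$$
Here $c_2\ge1$ depends only on $(A,L)$. Fix $\kappa>c_2$ and $u=u_0$.

* If $V=\mathbb G_a$, then $s=g-b\ge1$. This gives $\kappa u\le c_2$, which is false.
* If $V=0$ and $\omega|_{A'}\ne0$, then $s=g-b+1$. This gives $\kappa D\le c_2m$, which is false since $D\ge m$.

Hence $V=0$, $\omega|_{A'}=0$, and $(\kappa u)^{g-b}\deg_LA'\le c_2u^g$. It follows that $b>0$ and $\deg_LA'\le c_2u^g$. There are only finitely many abelian subvarieties of bounded degree, and they can be listed effectively.

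Since $u$ is fixed, $k\le c\log H$. We have shown that either $\|\gamma^*\omega\|\ge H^{-c}$, or $\omega$ vanishes on a member $A'\ne0$ of a finite list independent of $\omega$ and $H$.

In the second case $\omega=q^*\tilde\omega$, where $q:A\to A/A'$ is the quotient map and $\tilde\omega$ is an invariant form. The coordinates of $\tilde\omega$ in a fixed basis are fixed $\overline{\mathbb Q}$-linear forms in the $\beta_l$. So a fixed integer multiple of $\tilde\omega$ has type $(d',c'H)$, with $d',c'$ independent of $\omega$. Since $\gamma^*\omega=(q_0\gamma)^*\tilde\omega$, induction finishes the proof. ∎

## 5. Proof of Theorem B

Singular moduli are algebraic integers, so we may assume $|\alpha|_p\le1$. Choose a Weierstrass equation $\mathcal E$ over $\overline{\mathbb Q}$ with $j$-invariant $\alpha$, $p$-adically integral coefficients and unit discriminant. Let $E$ be its generic fibre and $\omega$ its Néron differential. Put $R=\operatorname{End}(E_0)$. Let $\mathcal M\subset H_{\rm cr}(E_0)$ be the $\overline{\mathbb Z}_p$-span of the de Rham lattice of $\mathcal E$.

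**Lemma 4.** *There is an effective $c_3\ge1$ with the following property. Let $n\ge2$. To each singular modulus $j$ with $|j-\alpha|_p\le p^{-c_3n}$ one can attach $\phi_j\in R$, of trace $0$ and degree $|\Delta|$, and a vector $\omega_j\in\mathcal M$, such that*
$$\phi_j^*\omega_j=\lambda\omega_j,\qquad\phi_j^*\omega-\lambda\omega\in p^n\mathcal M,\qquad\lambda^2=\Delta.$$
*The line spanned by $\omega_j$ determines $j$. It is the line spanned by $\omega$ only if $j=\alpha$.*

*Proof.* Add $s\mathbf b$ to the coefficient vector of $\mathcal E$, where $\mathbf b\in\mathbb Z^5$ is chosen so that the $j$-invariant is a non-constant function of $s$. Write this function as $N(s)/\operatorname{disc}(s)$.

The polynomial $N-\alpha\operatorname{disc}$ has zero constant term, and a non-zero coefficient $w$ in some degree $e\ge1$. Suppose $|j-\alpha|_p<|w|_p$. Then the Newton polygon of $N-j\operatorname{disc}$ gives a root $s$ with $|s|_p^e\le|j-\alpha|_p/|w|_p$. So for suitable $c_3$, the number $j$ is the invariant of a Weierstrass equation $\mathcal E'\equiv\mathcal E\pmod{p^n}$.

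Let $\omega_j$ be the Néron differential of $\mathcal E'$, and let $\phi_j$ be the reduction of $\sqrt\Delta\in\operatorname{End}(\mathcal E')$. By (F3), $\phi_j^*$ preserves $\mathcal M$, and $\omega_j\equiv\omega\pmod{p^n\mathcal M}$. Since $\phi_j^*\omega_j=\lambda\omega_j$ with $\lambda^2=\Delta$, the congruence follows. The last two assertions also follow from (F3). ∎

Now let $j\ne\alpha$ satisfy the hypothesis of Lemma 4. Fix a $\mathbb Z$-basis $e_1,\dots,e_r$ of $R$ and write $\phi_j=\sum x_ie_i$. The degree is a positive definite quadratic form on $R$, so the integers $x_i$ are $O(|\Delta|^{1/2})$.

Consider the homomorphism
$$\gamma=(1,e_1,\dots,e_r):E_0\to E_0^{\,r+1},$$
which does not depend on $j$, and the invariant form
$$\Omega=(-\lambda\omega,\ x_1\omega,\ \dots,\ x_r\omega)$$
on $E^{r+1}$. This form has type $(2,c|\Delta|^{1/2})$. By (F1),
$$\gamma^*\Omega=\phi_j^*\omega-\lambda\omega\in p^n\mathcal M.$$

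This class is non-zero. Otherwise $\omega$ and $\omega_j$ would both lie in the $\lambda$-eigenspace of $\phi_j^*$. That eigenspace is a line, because the eigenvalues are $\pm\lambda$, so we would have $j=\alpha$.

Part 2 of Theorem C now gives $n\le c\log|\Delta|$, with $c$ effective. Taking $n$ as large as Lemma 4 allows proves the theorem. If no $n\ge2$ is allowed, the bound is trivial. ∎

## 6. Proof of Theorem A and the corollary

All constants in this section are effective.

**Lemma 5.** *Let $v$ be a prime or $\infty$, and fix an embedding $\overline{\mathbb Q}\subset\mathbb C_v$. Given $\alpha\in\overline{\mathbb Q}$ and $0<\varepsilon<1$, there is $\varepsilon'>0$ such that only $O(|\Delta|^{1/2-\varepsilon'})$ singular moduli of discriminant $\Delta$ satisfy $|j-\alpha|_v<|\Delta|^{-\varepsilon}$. Each of them, other than $\alpha$, satisfies $-\log|j-\alpha|_v\ll(\log|\Delta|)^4$.*

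*Proof.* We may assume that $|\Delta|$ is large.

**The case $v=\infty$.** Fix $\tau_0$ with $j(\tau_0)=\alpha$. Each singular modulus in question is $j(\tau)$ for some
$$\tau=\frac{-b+\sqrt\Delta}{2a},\qquad 4a\mid b^2-\Delta,\qquad|\tau-\tau_0|\ll|j(\tau)-\alpha|^{1/3}.$$
The naive height of $\tau$ is $O(|\Delta|^{1/2})$, so (F5) gives the last assertion.

The integer $b=-|\Delta|^{1/2}\operatorname{Re}\tau/\operatorname{Im}\tau$ lies in an interval of length $O(|\Delta|^{1/2-\varepsilon/3})$. For each $b$, the divisor bound leaves $|\Delta|^{o(1)}$ choices of $a$. This gives the count.

**The case $v=p$.** The last assertion follows from Theorem B. For the count we may assume $|\alpha|_p\le1$. Apply Lemma 4 with
$$n=\left\lfloor\frac{\varepsilon\log|\Delta|}{c_3\log p}\right\rfloor.$$
Each $\phi_j^*$ has exactly two eigenlines, so the map $j\mapsto\phi_j$ is at most two-to-one. It therefore suffices to count the $\phi_j$. If $E_0$ is ordinary, there are at most two.

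Suppose $E_0$ is supersingular. The trace zero part $R^0$ of $R$ is a Euclidean lattice of rank $3$. Using the cup product, put $\ell(\phi)=\langle\phi^*\omega,\omega\rangle$. The linear form $\ell$ is non-zero on $R^0$, because $R$ spans the endomorphisms of $H_{\rm cr}(E_0)$. Its norm is effectively bounded below, because $R$ has discriminant $p^2$. Every $\phi_j$ lies in
$$R_n=\{\phi\in R^0:|\ell(\phi)|_p\le p^{-n}\}.$$
This sublattice has index $\gg p^n$ and contains $p^{n+c}R^0$ for a fixed integer $c$.

Apply Minkowski's theorem to the dual of $R_n$ under the trace pairing. It contains a non-zero $\mu'$ of length $O(p^{-n/3})$. The integers $\operatorname{tr}(\phi_j\mu')$ therefore take $O(1+|\Delta|^{1/2}p^{-n/3})$ values. Choose a non-zero multiple $\mu\in R^0$ of $\mu'$ with $\deg\mu\ll p^{2n}\le|\Delta|^2$.

We now count the $\phi\in R^0$ of degree $|\Delta|$ with a given value of $\operatorname{tr}(\phi\mu)$. Put $\nu=\phi\mu-\mu\phi$. Since $2\phi\mu=\operatorname{tr}(\phi\mu)+\nu$, the element $\nu$ determines $\phi$. It anticommutes with $\mu$, and its degree is the fixed number
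$$N=4|\Delta|\deg\mu-\operatorname{tr}(\phi\mu)^2\ll|\Delta|^3.$$
If $N=0$, then $\nu=0$. Otherwise fix one solution $\nu_1$. Each product $\nu\nu_1$ commutes with $\mu$, so it is an integer of norm $N^2$ in the imaginary quadratic field $\mathbb Q(\mu)$. The number of such integers is at most six times the number of divisors of $N^2$, which is $|\Delta|^{o(1)}$.

In total there are at most $|\Delta|^{1/2-\varepsilon/(3c_3)+o(1)}$ singular moduli. ∎

*Proof of Theorem A.* By (F6), $j$ is not conjugate to $\alpha$ once $|\Delta|$ is large. Put $K_j=\mathbb Q(\alpha,j)$ and
$$m_S(j)=\frac1{[K_j:\mathbb Q]}\sum_{v\in S\cup\{\infty\}}\ \sum_{\sigma:K_j\to\mathbb C_v}\log^+\frac1{|\sigma j-\sigma\alpha|_v}.$$
This is the contribution of the places above $S\cup\{\infty\}$ to $h(1/(j-\alpha))$.

An embedding $\sigma$ is determined by the pair $(\sigma j,\sigma\alpha)$, and $[K_j:\mathbb Q]\ge\operatorname{cl}(\Delta)$. Separate the terms with $|\sigma j-\sigma\alpha|_v\ge|\Delta|^{-\varepsilon}$ from the others, and apply Lemma 5 to each conjugate of $\alpha$. We obtain
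$$m_S(j)\le(\#S+1)\,\varepsilon\log|\Delta|+O_{\alpha,S,\varepsilon}\!\left(\frac{|\Delta|^{1/2-\varepsilon'}(\log|\Delta|)^4}{\operatorname{cl}(\Delta)}\right).$$
Compare the two terms with the two bounds in (F6). Since $\varepsilon$ is arbitrary,
$$m_S(j)=o(h(j))\quad\text{effectively, as }|\Delta|\to\infty.\tag{9}$$
On the other hand, $h(1/(j-\alpha))\ge h(j)-h(\alpha)-\log2$. So for large $|\Delta|$, some finite place not above $S$ contributes positively to this height. ∎

*Proof of the corollary.* Let $y$ be a pole of $\varphi$ with $\alpha=J(y)$ finite. Choose a non-constant function $\chi$ on $Y$ whose only pole is $y$. Then $\chi$ is integral over both $\overline{\mathbb Q}[\varphi]$ and $\overline{\mathbb Q}[1/(J-\alpha)]$. After multiplying it by a positive integer, we may assume it is integral over $\overline{\mathbb Z}[\varphi]$.

Let $P$ be as in the statement, with $j=J(P)\ne\alpha$. Integrality over $\overline{\mathbb Z}[\varphi]$ shows that $\chi(P)$ is an $S$-integer. Integrality over $\overline{\mathbb Q}[1/(J-\alpha)]$ then gives $h(\chi(P))\ll m_S(j)+1$. Since $\chi$ is non-constant, $h(j)\ll h(\chi(P))+1$. By (9) and (F6), $|\Delta|$ is bounded. ∎

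## 7. Proof of Theorem D

**(a)** Suppose first that $B$ is simple, that $\omega\in H_{\rm dR}(B)$ is non-zero, and that $\psi^*\omega\in H_{\rm dR}(A)$. The non-zero class $(\psi^*\omega,-\omega)\in H_{\rm dR}(A\times B)$ is killed by pull-back along $\gamma=(1,\psi)$. Theorem C gives a surjection $(a,b):A\times B\to Q\ne0$ with $a_0+b_0\psi=0$.

If $b=0$, then $a_0=0$ and so $a=0$, which is impossible. Hence $b$ has finite kernel, and $b'b=n$ for some $b':Q\to B$ and some integer $n\ge1$. Then $n\psi$ is the reduction of $-b'a$.

For general $B$, choose an isogeny from $B$ to a product of simple abelian varieties and apply this to each factor.

**(b)** Let $\psi$ be the Frobenius endomorphism of $E_0$ over a finite field of definition. Its eigenvalues are algebraic. If it had an eigenvector in $H_{\rm dR}(E)$, then a non-zero multiple of $\psi$ would lift, by (a). Since $E_0$ is ordinary, $\psi\notin\mathbb Z$, so $E$ would have CM.

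Up to a non-zero rational factor, $E_2(E,dx/y)$ is the slope of the unit-root eigenline in the basis $dx/y,\ x\,dx/y$ of a short Weierstrass model [K1, Appendix 2]. It is therefore transcendental.

**(c)** Let $e_1,\dots,e_4$ be a basis of $\operatorname{End}(E_0)$, and let $\omega\ne0$ be an invariant form on $E$. If the Hodge line were an algebraic point, the four vectors $e_i^*\omega$ would lie in a two-dimensional $\overline{\mathbb Q}$-vector space. They would then satisfy a non-trivial relation $\sum\beta_ie_i^*\omega=0$ over $\overline{\mathbb Q}$.

Apply Theorem C to $\gamma=(e_1,\dots,e_4):E_0\to E_0^4$. It gives a non-zero quotient of $E^4$, and hence a non-zero homomorphism $E^4\to E$, whose reduction kills $\gamma$. Since $\operatorname{End}(E)=\mathbb Z$, this is a non-trivial integer relation among the $e_i$, a contradiction.

**(d)** Let $N\in\{3,4\}$ and $p\equiv-1\pmod N$. Consider the elliptic curve $y^2=1-t^N$ with origin $(0,1)$. It has good reduction, and its de Rham cohomology has the basis
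$$\omega=dt/y,\qquad\eta=t^{N-2}dt/y.$$
For a primitive $N$-th root of unity $\zeta$, the automorphism $[\zeta]:t\mapsto\zeta t$ acts on these classes by $\zeta$ and $\zeta^{-1}$.

The Frobenius $\psi(t,y)=(t^p,y^p)$ satisfies $\psi[\zeta]=[\zeta^{-1}]\psi$. Hence $\psi^*\omega=\lambda\eta$ for some $\lambda\in\overline{\mathbb Q}_p$. No non-zero multiple of $\psi$ lifts, because endomorphism rings of elliptic curves in characteristic zero are commutative. By (a), $\lambda$ is transcendental.

The value of $\lambda$ is a case of the $p$-adic Chowla–Selberg formula of Ogus. We recall the computation. Write $1/y=\sum a_nt^{Nn}$, with $a_n=4^{-n}\binom{2n}{n}$. Restriction to the formal neighbourhood of the origin [K2, §5] shows that
$$\sum_n\frac{a_n\,t^{p(Nn+1)}}{Nn+1}-\lambda\sum_m\frac{a_m\,t^{Nm+N-1}}{Nm+N-1}\tag{10}$$
has $p$-adically bounded coefficients.

Put $w=(p+1)/N$, $n=(p^{2s}-1)/N$ and $m=pn+w-1$. The base $p$ digits of $n$ alternate between $p-w$ and $w-1$. Doubling $n$ thus produces exactly $s$ carries, so $|a_n|_p=p^{-s}$. The coefficient of $t^{p^{2s+1}}$ in (10) now shows that $\lambda a_m/a_n\to p$ as $s\to\infty$.

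We have $\lfloor m/p\rfloor=n$ and $\lfloor2m/p\rfloor=2n$. The identity $i!=\pm\Gamma_p(i+1)\,p^{\lfloor i/p\rfloor}\lfloor i/p\rfloor!$ gives
$$\frac{a_m}{a_n}=\pm4^{\,n-m}\frac{\Gamma_p(2m+1)}{\Gamma_p(m+1)^2}.$$
As $s\to\infty$, we have $m\to1/N-1$ and $4^{N(n-m)}\to4^{N-2}$ in $\mathbb Z_p$. So $\lambda$ is a non-zero algebraic multiple of $\Gamma_p(1/N)^2/\Gamma_p(2/N-1)$.

Finally, use $\Gamma_p(x+1)=-x\Gamma_p(x)$ for units $x$, and $\Gamma_p(x)\Gamma_p(1-x)=\pm1$. They show that $\lambda$ is a non-zero algebraic multiple of $\Gamma_p(1/4)^2$ when $N=4$, and of $\Gamma_p(1/3)^3$ when $N=3$. ∎
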